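\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{tabularx}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Kt}{\widetilde K}
\newcommand{\bs}{\mathbf s}
\newcommand{\ba}{\mathbf a}
\newcommand{\bc}{\mathbf c}
\newcommand{\bff}{\mathbf f}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\diag}{diag}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
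\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Multizeta values and maximal pro-$p$ extensions]
{Multizeta values and the maximal pro-$p$ extensions of cyclotomic function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Anderson and Thakur attached to each multizeta value for $\F_q[t]$ an entire
series in $T$, from which it is recovered at $T=t$. We evaluate these series at
a root of a prime $P$ instead. For every $q$ and every $P$, we prove that the
coordinates of these values generate exactly the maximal pro-$p$ extension of
the $P$-th cyclotomic function field that is unramified outside $P$ and split at
infinity. This answers the analogue of Ihara's question for Thakur's multizeta
values. When $w^2<q^{\deg P}$ and $q^{\deg P}>2$, we give a closed formula for
the degree of the field generated in weight at most $w$; it is governed by the
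dimension series of the multizeta values. We also prove an explicit reciprocity
law for these fields.
\end{abstract}

\maketitle

\section{Introduction}

Background on the arithmetic of function fields can be found in
\cite{Goss, T04}, and a survey of their multizeta values in \cite{T17}.

Thakur \cite{T10} showed that the $\F_p$-span of his multizeta values is an
algebra, and Lara Rodr\'iguez \cite{Lara} and Chen \cite{Chen} made the product
$\zeta(a)\zeta(b)$ explicit. All linear relations among these values are now
known, both over $\F_q(t)$ \cite{ND, CCM, IKLNP} and over $\F_q$
\cite{IKN, HHLL}.

Euler's multizeta values have a second side, which concerns Galois groups. They
are the periods of the fundamental group of
$\mathbb P^1\setminus\{0,1,\infty\}$, and the Galois action on the pro-$\ell$
fundamental group cuts out a pro-$\ell$ extension of $\Q(\mu_\ell)$ unramified
outside $\ell$. Ihara asked whether this is the \emph{maximal} such extension
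\cite{AI, Ihara}. For odd regular primes the answer is yes, by results of
Sharifi \cite{Sharifi} and Brown \cite{Brown}. In the function field case,
Anderson and Thakur \cite{AT09} realized the multizeta values as periods of
$t$-motives, and the search for analogues of Ihara's theory is among the
motivations given in \cite{T09}. So we can ask which field is cut out by the
$P$-adic realizations of these particular $t$-motives.

In this paper we answer this question for every prime $P$ of $\F_q[t]$, with no
regularity hypothesis. The field is the maximal pro-$p$ extension $M$ of the
$P$-th cyclotomic function field that is unramified outside $P$ and completely
split at infinity (Theorem~\ref{main}). The realizations modulo $P$ already
generate it. More precisely, the series which give the multizeta values at $T=t$
give generators of $M$ at a root $T=\xi$ of $P$, and up to $p$-th powers these
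special values generate the whole ring of functions with poles only above $P$
(Theorem~\ref{ring}). We then compute the degree of the subfield generated in
weight at most $w$, for $\deg P$ larger than an explicit bound
(Theorem~\ref{degree}). Finally, we determine the primes which split in that
subfield, in terms of finite multizeta sums (Theorem~\ref{reciprocity}).

The closest earlier results known to us are the following. Angl\`es and
Pellarin \cite{AP} showed that the Anderson--Thakur function $\omega$ yields
Gauss--Thakur sums and cyclotomic function fields at roots of unity. Our
construction extends theirs from the Carlitz period to multizeta values, and
from abelian to non-abelian extensions. The layer of weight one belongs to
the Kummer theory of Drinfeld modules \cite{Pink}. If $\deg P=1$, our special
values are the iterated sums of nilpotent Artin--Schreier theory \cite{Abr}, and
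the fact that they generate a maximal pro-$p$ extension is essentially known;
compare \cite{AB}. For $\deg P>1$, the difficulty is that the multizeta series
use only the powers of a single function, whereas Artin--Schreier theory
requires all functions on a curve, and on all of its covers. We overcome it by
means of the Euler--Carlitz relation for $\zeta(q-1)$ and an integrality
argument (Proposition~\ref{key}).

\section{Frequently used notation}

\noindent
\begin{tabularx}{\linewidth}{l X}
$q$ & a power of the prime $p$\\
$A$, $K$, $K_\infty$ & $\F_q[t]$, $\F_q(t)$, $\F_q((1/t))$\\
$A_{d^+}$ & the set of monic elements of $A$ of degree $d$\\
$\lambda$ & a fixed root of $\lambda^{q-1}=-t$\\
$\Kt$ & $K_\infty(\lambda)=\F_q((1/\lambda))$, with absolute value $|\cdot|$\\
$T$ & a variable independent of $t$\\
$P$, $n$, $Q$ & a monic prime of $A$, its degree, and $Q=q^n$\\
$F_m$ & $\F_q[T]/(P(T)^m)$\\
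$F$, $\xi$ & the field $F_1$, and the class of $T$ in it\\
$k_F$ & $k\otimes_{\F_q}F$, for an $\F_q$-algebra $k\subset\Kt$; thus
$\Kt_F=F((1/\lambda))$\\
$\sigma$ & the $q$-th power map on scalars, extended so as to fix $T$, $F_m$ and $F$\\
$\Lambda_a$ & the $a$-torsion of the Carlitz module, on which $t$ acts by
$x\mapsto tx+x^q$\\
$C$ & the cyclotomic function field $K(\Lambda_P)$\\
$M$ & the maximal pro-$p$ extension of $C$ unramified outside $P$ in which all
infinite places of $C$ split completely
\end{tabularx}

\medskip
All algebraic extensions of $K$ are taken in a fixed algebraic closure of $\Kt$.
We use the following facts from \cite{Hayes}. The field $K(\Lambda_{P^m})$ lies
in $\Kt$, is Galois over $K$ with group $(A/P^m)^\times$, and is unramified at
the finite primes other than $P$. Moreover $CK_\infty=\Kt$. Hence the infinite
places of $C$ split completely in a Galois extension of $K$ containing $C$ if
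and only if that extension lies in $\Kt$. In particular $M\subset\Kt$.

\section{Thakur multizeta values}

Let $\bs=(s_1,\dotsc,s_r)$ be a tuple of positive integers. Its \emph{depth} is
$r$ and its \emph{weight} is $\sum s_i$. Thakur's \emph{multizeta value} is
\[
\zeta(\bs)=\sum_{d_1>\dotsb>d_r\ge0}S_{d_1}(s_1)\dotsm S_{d_r}(s_r),
\qquad S_d(k)=\sum_{a\in A_{d^+}}a^{-k}.
\]
The entire series $\Omega=\lambda^{-q}\prod_{i\ge1}(1-T/t^{q^i})\in\Kt[[T]]$
satisfies
\begin{equation}\label{omega}
\Omega=(T-t^q)\,\sigma\Omega ,
\end{equation}
and $1/\Omega(t)$ is a fundamental period of the Carlitz module.

\begin{definition}
A \emph{letter} of weight $k\ge1$ is a series $f=\varphi\,\Omega^k$ with
$\varphi\in A[T]$ and $\deg_t\varphi<kq/(q-1)$. For a word
$\bff=(f_1,\dotsc,f_r)$ of letters, put
\[
I(\bff)=\sum_{d_1>\dotsb>d_r\ge0}\sigma^{d_1}(f_1)\dotsm\sigma^{d_r}(f_r),
\qquad I(\emptyset)=1 .
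\]
We write $L(\bs)=I(\Omega^{s_1},\dotsc,\Omega^{s_r})$, and $L_{<e}(\bs)$ for the
part of this sum with $d_1<e$.
\end{definition}

By the degree condition, $\sigma^df\to0$ uniformly on bounded sets, so $I(\bff)$
is entire. Separating the terms with $d_r=0$ gives
\begin{equation}\label{rec}
I(f_1,\dotsc,f_r)=\sigma I(f_1,\dotsc,f_r)+f_r\,\sigma I(f_1,\dotsc,f_{r-1}).
\end{equation}
Let $\Psi=\Psi_\bff$ be the lower triangular matrix with entries
$\Psi_{ji}=I(f_{i+1},\dotsc,f_j)$, $0\le i\le j\le r$. Let $N$ be the matrix
whose only nonzero entries are $N_{j,j-1}=f_j$. Then \eqref{rec} becomes
\begin{equation}\label{matrix}
\Psi=(1+N)\,\sigma\Psi .
\end{equation}

The next theorem is due to Anderson and Thakur \cite{AT90, AT09}.

\begin{theorem}\label{AT}
There are letters $h_k\Omega^k$, $k\ge1$, with $h_k=1$ for $k\le q$, such that
the series $Z(\bs)=I(h_{s_1}\Omega^{s_1},\dotsc,h_{s_r}\Omega^{s_r})$ satisfies
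\[
Z(\bs)\big|_{T=t}=\Gamma_{s_1}\dotsm\Gamma_{s_r}\,
\Omega(t)^{s_1+\dotsb+s_r}\,\zeta(\bs).
\]
Here $\Gamma_k\in A\setminus\{0\}$ is the Carlitz factorial of $k-1$.
\end{theorem}

So $Z(\bs)=L(\bs)$ when all $s_i\le q$. After its rows are multiplied by powers
of $\Omega$, the matrix $\Psi$ belonging to $Z(\bs)$ is the rigid analytic
trivialization of the $t$-motive attached to $\zeta(\bs)$. The $P$-adic Galois
representation of that $t$-motive is given by the solutions of \eqref{omega} and
\eqref{matrix} modulo the powers of $P(T)$.

\section{Relations between multizeta values}

Let $\mathcal Z_w$ be the $K$-span of the multizeta values of weight $w$, and let
$\mathcal Z=\bigoplus\mathcal Z_w$. By \cite{CCM, IKLNP},
\[
\sum_{w\ge0}(\dim_K\mathcal Z_w)\,x^w=\frac{1-x^q}{1-x-\dotsb-x^q}.
\]
Therefore $\mathcal Z/\zeta(q-1)\mathcal Z$ has Hilbert series
\begin{equation}\label{series}
\frac{(1-x^{q-1})(1-x^q)}{1-x-\dotsb-x^q}
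=\sum_{k\ge0}a_kx^k=\prod_{k\ge1}(1-x^k)^{-e_k}.
\end{equation}
This identity defines the integers $a_k$ and $e_k$. Our proofs do not use the
dimension theorem, but the same series will appear on the Galois side.

We need three relations among the series $L(\bs)$. The second deforms the
Euler--Carlitz evaluation of $\zeta(q-1)$. The third deforms the reduction
process of \cite{ND, CCM, IKLNP}, in the form used in \cite{IKN, Hu}. Put
\[
D=T^q-T,\qquad b=(T^q-t^q)\,\Omega^{q-1}.
\]

\begin{proposition}\label{relations}
\begin{enumerate}
\item[a)] The product $L(\bs)L(\bs')$ is a sum of series $L(\bs'')$. Each $\bs''$
has as weight the sum of the two weights, and its depth is at least that of
$\bs'$. The same holds for $L_{<e}$.
\item[b)] We have $\sigma^db=b-D\,L_{<d}(q-1)$ for $d\ge0$, and
$b=1+D\,L(q-1)$.
\item[c)] Each $L(\bs)$ is an $\F_q[T,b]$-linear combination of series $L(\bs')$
with all entries at most $q$ and with weight at most that of $\bs$.
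\end{enumerate}
\end{proposition}

\begin{proof}
a) This is the usual sum shuffle: we split the range of summation according to
the relative order of all the indices.

b) By \eqref{omega},
$\sigma b=(T-t^q)^q(\sigma\Omega)^{q-1}=(T-t^q)\Omega^{q-1}$. Hence
$b-\sigma b=D\Omega^{q-1}$, and the first formula follows by telescoping. Since
$\lambda^{q(q-1)}=-t^q$, we have $\sigma^db\to1$, which gives the second.

c) Write $\Omega_d=\sigma^d\Omega$. The formula for $\sigma b$ shows that
$\Omega_d^q=\Omega_{d+1}\sigma^{d+1}b$. Let $\bs=(\ba,q+k,\bc)$ with $k\ge1$. For
$0\le m\le\infty$,
\begin{align*}
L_{<m}(q+k,\bc)+L_{<m}(q,k,\bc)&=\sum_{d<m}\Omega_d^q\,L_{<d+1}(k,\bc)\\
&=\sum_{e\le m}\Omega_e\bigl(b-D\,L_{<e}(q-1)\bigr)L_{<e}(k,\bc).
\end{align*}
By a), write $L_{<e}(q-1)L_{<e}(k,\bc)=\sum L_{<e}(\bs'')$. Let $\ba^+$ be $\ba$
with its last entry increased by one. Taking for $m$ the last summation index of
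$\ba$ and summing over the indices of $\ba$, we get
\begin{align*}
L(\bs)=-L(\ba,q,k,\bc)&+b\bigl(L(\ba,1,k,\bc)+L(\ba^+,k,\bc)\bigr)\\
&-D\sum\bigl(L(\ba,1,\bs'')+L(\ba^+,\bs'')\bigr).
\end{align*}
(If $\ba$ is empty, we take $m=\infty$ and omit the terms with $\ba^+$.) The
tuples multiplied by $b$ have smaller weight. Every other tuple on the right has
the weight of $\bs$, and it has either greater depth, or the same depth and is
lexicographically greater. There are finitely many tuples of each weight, so the
process terminates.
\end{proof}

\section{Main results}

An entire series $\sum c_jT^j$ has a well-defined image in
$\Kt\otimes_{\F_q}F_m$. This reduction is a ring homomorphism commuting with
$\sigma$, and for $m=1$ it is evaluation at $T=\xi$. The \emph{coordinates} of an
element of $\Kt\otimes F_m$ are its coefficients in $\Kt$ with respect to the
basis $1,T,\dotsc,T^{mn-1}$. Galois groups act through the coordinates.

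\begin{definition}\label{fields}
\begin{enumerate}
\item Let $H^{(m)}$ be the field generated over $K$ by the coordinates of all the
series $Z(\bs)$ modulo $P(T)^m$.
\item Put $u=\Omega(\xi)$, and define the \emph{multiple Gauss sums} by
\[
\gamma(\bs)=L(\bs)\big|_{T=\xi}
=\sum_{d_1>\dotsb>d_r\ge0}(\sigma^{d_1}u)^{s_1}\dotsm(\sigma^{d_r}u)^{s_r}
\in F((1/\lambda)).
\]
\item For $w\ge1$, let $\cO_w$ be the $A[1/P]$-algebra generated by the
coordinates of the $\gamma(\bs)$ of weight at most $w$, and let $H_w$ be its
fraction field. Put $H_0=C$, $\cO=\bigcup\cO_w$ and $H=\bigcup_{w\ge1}H_w$.
\item Let $R$ be the $F$-span of all the $\gamma(\bs)$, including
$\gamma(\emptyset)=1$.
\end{enumerate}
\end{definition}

From now on $b$ and $D$ also denote their values at $\xi$. By
Proposition~\ref{relations}, $R$ is an $F$-algebra containing $b$, and it is
generated by the values $Z(\bs)(\xi)$ with all $s_i\le q$. In particular,
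\begin{equation}\label{chain}
H\subset H^{(1)}\subset H^{(2)}\subset\dotsb .
\end{equation}

The next proposition is well known; see \cite{AP}.

\begin{proposition}\label{abelian}
\begin{enumerate}
\item[a)] We have $u^{Q-1}\prod_{j=1}^n(\xi-t^{q^j})=1$. So $u$ has a pole at
every place above $P$, a zero at every infinite place, and no other zeros or
poles.
\item[b)] The coordinates of $\Omega$ modulo $P(T)^m$ lie in
$A[1/P][\Lambda_{P^m}]$. Those of $u$ generate $A[1/P][\Lambda_P]$ over $A[1/P]$.
\item[c)] There is a character $\chi$ of $\Gal(K^{\mathrm{sep}}/K)$ with values in
$F_m^\times$ such that $g\Omega=\chi(g)\Omega$ modulo $P(T)^m$. For $m=1$ it
identifies $\Gal(C/K)$ with $F^\times$.
\end{enumerate}
\end{proposition}

\begin{proof}
a) On $F((1/\lambda))$, the map $\sigma^n$ is the $Q$-th power map. Since
$u\ne0$, the identity follows by iterating \eqref{omega}. The roots of
$\prod_j(\xi-t^{q^j})$ are exactly the roots of $P$.

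b) In $\Kt\otimes F_m$, put $\omega=1/((T-t)\Omega)$. By \eqref{omega},
$t\omega+\sigma\omega=T\omega$. Thus the Carlitz action of $a\in A$ on the
coordinates of $\omega$ is multiplication of $\omega$ by $a(T)$. So these
coordinates span a nonzero $A$-submodule of $\Lambda_{P^m}$, and this submodule
is $\Lambda_P$ when $m=1$. The element $\Omega^{-1}=(T-t)\omega$ of
$A[1/P][\Lambda_{P^m}]\otimes F_m$ is a unit, because by a) it is a unit modulo
the nilpotent element $P(T)$. This proves the first claim. For the second, note
that for $m=1$ part a) gives $\omega\in A[1/P]_F[u]$.

c) By \eqref{omega}, $g\Omega/\Omega$ is fixed by $\sigma$, so it lies in $F_m$.
For $m=1$, b) shows that $\chi$ is injective on $\Gal(C/K)$, a group of order
$Q-1$.
\end{proof}

\begin{proposition}\label{upper}
Let $\bff=(f_1,\dotsc,f_r)$ be a word, let $k_j$ be the total weight of
$f_1,\dotsc,f_j$, and consider $\Psi=\Psi_\bff$ modulo $P(T)^m$.
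\begin{enumerate}
\item[a)] The coordinates of $\Psi$ are separable over $K$. For
$g\in\Gal(K^{\mathrm{sep}}/K)$,
\begin{equation}\label{action}
g\Psi=\Delta_g\Psi\Delta_g^{-1}\rho(g),\qquad
\Delta_g=\diag\bigl(\chi(g)^{k_0},\dotsc,\chi(g)^{k_r}\bigr),
\end{equation}
where $\rho(g)$ is a unipotent lower triangular matrix over $F_m$. The map
$g\mapsto\Delta_g^{-1}\rho(g)$ is a representation.
\item[b)] The coordinates of $\Psi$ lie in $M$.
\item[c)] For $w\ge1$, the field $H_w$ contains $C$ and is Galois over $K$, and
$\cO_w$ is the integral closure of $A[1/P]$ in $H_w$.
\end{enumerate}
\end{proposition}

\begin{proof}
Start with $A[1/P][\Lambda_{P^m}]$ and adjoin the coordinates of the entries of
$\Psi$ in order of increasing depth. By \eqref{rec}, each new coordinate $x$
satisfies
\begin{equation}\label{AS}
x-x^q=y,\qquad\text{with $y$ in the ring already constructed.}
\end{equation}
So the resulting fraction field $k$ is separable of $p$-power degree over $C$,
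and it is unramified at the finite primes other than $P$.

a) Both $g\Psi$ and $\Delta_g\Psi\Delta_g^{-1}$ solve
$Y=(1+\Delta_gN\Delta_g^{-1})\,\sigma Y$. Hence the matrix $\rho(g)$ defined by
\eqref{action} is fixed by $\sigma$. The matrix $Y_0=\diag(\Omega^{-k_j})\Psi$
satisfies $gY_0=Y_0\Delta_g^{-1}\rho(g)$, which gives the last claim.

b) By a), $k/K$ is Galois. Since $k\subset\Kt$, the infinite places of $C$ split
completely in $k$. Thus $k\subset M$.

c) Since $u=\gamma(1)-\sigma\gamma(1)$, the ring $\cO_w$ contains $\Lambda_P$, and
\eqref{action} shows that $H_w/K$ is Galois. If we adjoin to an integrally closed
domain a root of a monic polynomial whose discriminant is a unit, the resulting
domain is integrally closed. The ring $\cO_w$ is obtained from $A[1/P]$ by such
steps: first for the Carlitz polynomial of $P$, whose derivative is $P$, and then
for the equations \eqref{AS}.
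\end{proof}

\begin{definition}
Let $\cG=\Gal(H/K)=\Gal(H_F/F(t))$. Put
\[
B=\{x\in\cO_F: |gx|\le1\text{ for all }g\in\cG\},\qquad
\fm=\{x\in\cO_F: |gx|<1\text{ for all }g\in\cG\}.
\]
For $x\in B$ and $g\in\cG$, let $\bar x(g)\in F$ be the constant term of
$gx\in F[[1/\lambda]]$.
\end{definition}

The ring $\cO_F$ is the integral closure of $A[1/P]$ in $H_F$, and $\cG$ permutes
the infinite places of $H_F$ transitively. So $B$ is the ring of all elements of
$H_F$ with poles only above $P$, and $\fm$ consists of those that vanish at
every infinite place. Both are stable under $\sigma$, because
$|\sigma x|=|x|^q$. At $T=\xi$, the entries of $\Psi-1$ have absolute value less
than $1$. Hence, by \eqref{action},
\begin{equation}\label{constant}
\text{$\rho(g)$ is the matrix of constant terms of $g\Psi(\xi)$.}
\end{equation}
In particular $R\subset B$.

For $x\in F((1/\lambda))$ with $|x|<1$, put $\cS(x)=\sum_{d\ge0}\sigma^dx$.

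\begin{proposition}\label{key}
\begin{enumerate}
\item[a)] $\cS(uR[u])\subset R$.
\item[b)] If $x\in\cO_F$, then $x^Q\in R[u,1/u]$.
\item[c)] If $h\in\fm$, then $h^{Q^j}\in uR[u]$ for some $j$.
\end{enumerate}
\end{proposition}

\begin{proof}
a) By \eqref{rec}, $R\subset(\sigma R)[u]$. So $uR[u]$ lies in the $F$-span of the
elements $u^k\sigma\gamma(\bs)$ with $k\ge1$. For these,
$\cS(u^k\sigma\gamma(\bs))=\gamma(\bs,k)$.

b) Let $R_1=R[u,1/u]$. Since $b\in R$, we have $t^q=\xi^q-bu^{1-q}\in R_1$. By
Proposition~\ref{abelian} a), the elements $\xi-t^{q^j}$, $1\le j\le n$, are then
units of $R_1$. Therefore so are
\[
\sigma u=\frac{u}{\xi-t^q}\qquad\text{and}\qquad
P(t)^Q=\prod_{j=1}^n(t^{q^j}-\xi)^{q^{n-j}}.
\]
By \eqref{rec} and induction on the depth, $\sigma\gamma(\bs)\in R[u]$. Hence
$\sigma R_1\subset R_1$.

The coordinates of $\gamma(\bs)$ are $F$-linear combinations of the values
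$L(\bs)(\xi^{q^j})$, $0\le j<n$. Thus $\cO_F$ is generated over $F$ by $t$, $1/P$
and these values. Finally,
\[
L(\bs)(\xi^{q^j})^{q^{n-j}}=\sigma^{n-j}\gamma(\bs)\in R_1 .
\]
So the $Q$-th power of every generator lies in $R_1$.

c) Choose a finite extension of $F(t)$ in $H_F$ containing $h$ and $u$. In this
field $u$ has finitely many zeros. They are the infinite places, and $h$ vanishes
at all of them. So there is a power $c>1$ of $Q$ such that $y=h^c/u$ has poles
only above $P$. Every place above $P$ is a pole of $u$, so $y$ is integral over
$F[u]$. Therefore $R[u][y]$ is a finitely generated $R[u]$-module. By b) it lies
in $R[u,1/u]$, so $u^aR[u][y]\subset R[u]$ for some $a$. If $c'>a$ is a power of
$Q$, then
\[
h^{cc'}=u^{c'}y^{c'}\in uR[u].\qedhere
\]
\end{proof}

\begin{theorem}\label{main}
For every $q$, every prime $P$ and every $m\ge1$,
\[
H=H^{(m)}=M .
\]
That is, the $P$-adic realizations of the multizeta $t$-motives cut out the
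maximal pro-$p$ extension of $K(\Lambda_P)$ that is unramified outside $P$ and
completely split at infinity. This field is generated over $K$ by the coordinates
of the values $Z(\bs)(\xi)$ with all $s_i\le q$. The same coordinates generate
the integral closure of $A[1/P]$ in $M$ as an $A[1/P]$-algebra.
\end{theorem}

\begin{proof}
By \eqref{chain} and Proposition~\ref{upper}, it is enough to prove that $H=M$.

Let $h\in\fm$, and take $j$ as in Proposition~\ref{key} c). Since
$h^{Q^j}=\sigma^{nj}h$, part a) of that proposition gives
\begin{equation}\label{sum}
\cS(h)=h+\sigma h+\dotsb+\sigma^{nj-1}h+\cS(h^{Q^j})\in H_F .
\end{equation}

Suppose that $H\ne M$. Then $\Gal(M/H)$ is a nontrivial pro-$p$ group, so there
is $x\in M\setminus H$ with $h=x^p-x\in H$. Let $k\subset H$ be a finite extension
of $C$ containing $h$. The places of $k$ not above $P$ form an affine curve
$\operatorname{Spec}B_k$, over which $k(x)/k$ is unramified. By Artin--Schreier
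theory, $H^1_{\text{\'et}}(\operatorname{Spec}B_k,\Z/p)$ is the cokernel of
$y\mapsto y^p-y$ on $B_k$. So, after changing $x$ by an element of $k$, we may
assume that $h\in B_k$.

Each infinite place $v$ of $k$ has residue field $\F_q$ and splits in $k(x)$.
Hence $h(v)=c_v^p-c_v$ for some $c_v\in\F_q$. Choose $y\in B_k$ with $y(v)=c_v$
for all these $v$, and replace $x$ by $x-y$. Now $h\in\fm$. The roots of $X^p-X=h$
are the elements of $\F_p-\sum_{i\ge0}h^{p^i}$. By \eqref{sum},
\[
\sum_{i\ge0}h^{p^i}=\cS\bigl(h+h^p+\dotsb+h^{q/p}\bigr)\in H_F\cap\Kt=H .
\]
Thus $x\in H$, a contradiction.
\end{proof}

If we allow $p$-th powers, we need neither $t$ nor the passage to coordinates.

\begin{theorem}\label{ring}
Let $x\in F((1/\lambda))$. The following are equivalent.
\begin{enumerate}
\item $x$ lies in $M_F$ and has poles only above $P$.
\item For some $j$, $x^{Q^j}$ is an $F$-linear combination of multiple Gauss
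sums.
\end{enumerate}
\end{theorem}

\begin{proof}
By Theorem~\ref{main}, (1) says that $x\in B$. Assume (2), so that
$x^{Q^j}\in B$. Then $x$ is purely inseparable over $M_F$. It is also separable
over $F(t)$, as is every algebraic element of $F((1/\lambda))$. So $x\in M_F$, and
then $x\in B$.

Conversely, let $x\in B$. Suppose that $g,g'\in\cG$ satisfy $\bar y(g)=\bar y(g')$
for all $y\in R$. Since $\bar b(g)=\chi(g)^{q-1}$, the ratio $c=\chi(g')/\chi(g)$
lies in $\F_q^\times$. The automorphism $\lambda\mapsto c^{-1}\lambda$ of $\Kt$
preserves constant terms, and it restricts to an element $\varepsilon\in\cG$ with
$\chi(\varepsilon)=c$. By \eqref{action} and \eqref{constant}, $\varepsilon g$ and
$g'$ act in the same way on every $\gamma(\bs)$. Hence $g'=\varepsilon g$, and
$\bar x(g)=\bar x(g')$.

All these functions are locally constant, and $\cG\times\cG$ is compact. So there
are $y_1,\dotsc,y_l\in R$ such that $\bar x$ is a function of
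$\bar y_1,\dotsc,\bar y_l$. Every function $F^l\to F$ is a polynomial, so there is
$y\in R$ with $h=x-y\in\fm$. By Proposition~\ref{key}, for some $j$,
\[
h^{Q^j}=\cS\bigl((h-\sigma h)^{Q^j}\bigr)\in R .
\]
Therefore $x^{Q^j}=y^{Q^j}+h^{Q^j}\in R$.
\end{proof}

\begin{corollary}
The absolute Galois group of $C$ acts on the $P$-adic realizations of the
multizeta $t$-motives, taken together, with image a free pro-$p$ group of
infinite rank.
\end{corollary}

\begin{proof}
By Theorem~\ref{main}, the image is $\Gal(M/C)$. Let $Y=\operatorname{Spec}B_C$ be
as in the proof of that theorem, and let $\Pi$ be the maximal pro-$p$ quotient of
$\pi_1(Y)$. By the Artin--Schreier sequence, $H^1_{\text{\'et}}(Y,\Z/p)$ is
infinite and $H^2_{\text{\'et}}(Y,\Z/p)=0$. So $\Pi$ is free of infinite rank
\cite[I.4.2]{Serre}. An element of $B_C$ can take arbitrary values at the finitely
many infinite places. Hence Frobenius elements at these places are independent in
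the Frattini quotient of $\Pi$, and they are part of a basis. The group
$\Gal(M/C)$ is the quotient of $\Pi$ by the closed normal subgroup they generate.
\end{proof}

\begin{example}
For $P=t$, we have $u=\lambda^{-q}$ and
$\gamma(\bs)=\sum u^{s_1q^{d_1}+\dotsb+s_rq^{d_r}}$. This is the case mentioned in
the introduction. For $q=2$ and $P=t^2+t+1$, we have $F=\F_4$ and
\[
u^3=\frac1{(\xi+t^2)(\xi+t^4)},\qquad
\sigma^du=\frac{u}{(\xi+t^2)(\xi+t^4)\dotsm(\xi+t^{2^d})} .
\]
Here $C$ is a cyclic cubic extension of $\F_2(t)$, and the sums $\gamma(\bs)$ with
entries $1$ and $2$ give all of its $2$-extensions that are unramified outside $P$
and split at infinity.
\end{example}

\begin{remark}
By \cite{Hu}, the shuffle algebra of the multizeta values is isomorphic to the
sum shuffle algebra of Proposition~\ref{relations} a). Thus $R$ is a quotient of
the shuffle algebra over $F$. By Theorem~\ref{ring}, the coefficients computed in
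\cite{Lara, Chen} therefore also describe, up to Frobenius, the multiplication in
the ring $B$.
\end{remark}

\section{Closed formulas for the degrees}

In this section we compute $[H_w:C]$. Put $G=\Gal(H/C)$ and $G_k=\Gal(H_k/C)$. All
series are evaluated at $T=\xi$, and the functions $\bar x$ are restricted to $G$.
We assume throughout that $w<Q-1$.

Put $X=t^q$. For $k\ge1$, define
\[
\cB_k=\{x\in F[X]u^k:|x|\le1\},\quad
\cL_k=\{x\in\cB_k:|x|<1\},\quad
\cC_k=\{x\in\cB_k:\sigma x\in\cB_k\}.
\]
So $\varphi(X)u^k$ lies in $\cB_k$ if $\deg\varphi\le k/(q-1)$, and in $\cL_k$ if
the inequality is strict. The elements of $\cL_k$ are values of letters of weight
$k$, and $\cL_k$ is spanned by the $b^ju^{k-j(q-1)}$ with $j(q-1)<k$. Clearly
$\cB_j\cL_k\subset\cL_{j+k}$. Since $\sigma$ preserves constant terms,
$(1-\sigma)\cC_k\subset\cL_k$. For $1\le k\le w$, choose $\cE_k\subset\cL_k$ giving
a basis of $\cL_k/(1-\sigma)\cC_k$, and put $\cE=\bigcup\cE_k$.

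\begin{proposition}\label{letters}
\begin{enumerate}
\item[a)] The set $\cE_k$ has $\lceil k/q\rceil-1$ elements if $q-1$ divides $k$,
and $\lceil k/q\rceil$ elements otherwise.
\item[b)] No nontrivial $F$-linear combination of $\cE$ lies in $(1-\sigma)C_F$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Proposition~\ref{abelian} c), $C_F=\bigoplus_{k=0}^{Q-2}F(t)u^k$. Each summand
is stable under $\sigma$, because
\begin{equation}\label{twist}
\sigma\bigl(h(t)u^k\bigr)=h(t^q)\,(\xi-t^q)^{-k}u^k .
\end{equation}

a) By \eqref{twist}, an element $\varphi(X)u^k\in\cB_k$ lies in $\cC_k$ if and only
if $(X-\xi^q)^{\lceil k/q\rceil}$ divides $\varphi$. So
\[
\dim\cC_k=\Bigl\lfloor\frac k{q-1}\Bigr\rfloor+1-\Bigl\lceil\frac kq\Bigr\rceil,
\qquad\dim\cL_k=\Bigl\lceil\frac k{q-1}\Bigr\rceil .
\]
The kernel of $1-\sigma$ is $F$, which meets $\cC_k$ trivially as $0<k<Q-1$. The
formula follows.

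b) Using the direct sum, it is enough to show that if $y=h(t)u^k$ and
$(1-\sigma)y\in\cL_k$, then $y\in\cC_k$. By \eqref{twist},
\[
h(t)-h(t^q)(\xi-t^q)^{-k}\in F[t^q].
\]
Suppose that $h$ has a finite pole, and let $\alpha$ be one of maximal order $\mu$.
The second term has a pole of order at least $q\mu$ at $\alpha^{1/q}$, and so does
$h$. This is a contradiction. Hence $h$ is a polynomial, and the same equation shows
that $h\in F[X]$. If $|y|>1$, then $|(1-\sigma)y|=|y|^q>1$, which is false. Thus
$y\in\cB_k$, and $\sigma y=y-(1-\sigma)y\in\cB_k$.
\end{proof}

Consider a word $\bff$ with letters in the spaces $\cL_j$ and total weight at most
$k$. Substitute $\sigma^db=b-D\,L_{<d}(q-1)$ in $I(\bff)$ and order the indices. We
find that $I(\bff)$ is an $F[b]$-linear combination of sums $\gamma(\bs)$ of weight
at most $k$. Also $\bar b=1$ on $G$. So the following two descriptions agree.

\begin{definition}
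Let $W_k$ be the space of functions $G\to F$ spanned by the $\overline{\gamma(\bs)}$
of weight at most $k$, or equivalently by the $\overline{I(\bff)}$ with $\bff$ as
above. The empty word is included.
\end{definition}

On $G$, equation \eqref{action} reads $g\Psi=\Psi\rho(g)$, and $\rho$ is a
representation whose $(r,0)$ entry is $\overline{I(\bff)}$. In particular,
\begin{equation}\label{kernel}
\Gal(H/H_k)=\{g\in G:\psi(g)=\psi(1)\text{ for all }\psi\in W_k\}.
\end{equation}
For a function $\psi$ on a group, write
$\partial\psi(g,h)=\psi(gh)-\psi(g)-\psi(h)$. Fix $g_0\in\cG$ such that
$c=\chi(g_0)$ generates $F^\times$, and put $\delta(g)=g_0^{-1}gg_0$. For
$0\le k\le w$, let
\[
V_k=\{\psi\in W_w:\psi\circ\delta=c^k\psi\}.
\]

\begin{proposition}\label{grading}
Let $0\le k\le w$.
\begin{enumerate}
\item[a)] $W_k=V_0\oplus\dotsb\oplus V_k$, and $V_iV_{k-i}\subset V_k$.
\item[b)] If $k\ge1$ and $\psi\in V_k$, then $\psi(1)=0$ and
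$\partial\psi\in\sum_{0<i<k}V_i\otimes V_{k-i}$.
\item[c)] $\dim V_k=a_k$, where $a_k$ is defined by \eqref{series}.
\end{enumerate}
\end{proposition}

\begin{proof}
a) By Proposition~\ref{upper} a), $\rho(\delta g)=J^{-1}\rho(g)J$, where $J$ is lower
triangular with diagonal entries $c^{-k_j}$. Looking at the $(r,0)$ entry, we see
that $\delta$ preserves $W_k$ and acts on $W_k/W_{k-1}$ as $c^k$. The scalars
$1,c,\dotsc,c^w$ are distinct, so $W_k$ is the sum of the stated eigenspaces. The
second claim follows because $W_iW_j\subset W_{i+j}$ by the sum shuffle.

b) We have $\psi(1)=c^k\psi(1)$, so $\psi(1)=0$. Since $\rho$ is a representation,
the function $\psi(gh)$ lies in $\bigoplus_{i+j\le k}V_i\otimes V_j$. It has
eigenvalue $c^k$ under $\delta\times\delta$, so only terms with $i+j=k$ occur.
Setting $g=1$ and then $h=1$ identifies the two extreme terms.

c) We show that the functions $\overline{I(\bff)}$, for $\bff$ a word in $\cE$ of
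weight at most $k$, form a basis of $W_k$.

For $y\in\cC_j$, telescoping gives
\[
I(\dotsc,f,(1-\sigma)y,f',\dotsc)
=I(\dotsc,f,\sigma(y)f',\dotsc)-I(\dotsc,fy,f',\dotsc).
\]
If $(1-\sigma)y$ is the last letter, the first term is to be read as
$y\,I(\dotsc,f)$. If it is the first letter, the second term is the constant term of
$y$ times $I(f',\dotsc)$. Since $y\in C_F$, the function $\bar y$ is constant on $G$.
The words on the right are shorter and their weight is no greater. By induction on
the depth, the words in $\cE$ span.

For $f\in\cE$, the function $\overline{I(f)}(g)=gI(f)-I(f)$ is a homomorphism. If a
linear combination of these homomorphisms vanishes, then the corresponding
combination of the $I(f)$ lies in $C_F$. Since $(1-\sigma)I(f)=f$,
Proposition~\ref{letters} b) shows that the combination is trivial. Now we use the
usual argument for iterated integrals. Extend functions linearly to the group ring,
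and evaluate at $(g_r-1)\dotsm(g_1-1)$. A word of depth less than $r$ gives $0$, and
$(f_1,\dotsc,f_r)$ gives $\prod_i\overline{I(f_i)}(g_i)$. These products are linearly
independent functions on $G^r$. So the words of maximal depth in any linear relation
have coefficient zero, which proves independence.

Thus $\dim V_k$ is the number of words in $\cE$ of weight $k$. By
Proposition~\ref{letters} a), this is the coefficient of $x^k$ in
\[
\Bigl(1-\frac{x}{(1-x)(1-x^q)}+\frac{x^{q-1}}{1-x^{q-1}}\Bigr)^{-1}
=\frac{(1-x)(1-x^{q-1})(1-x^q)}{1-2x+x^{q+1}},
\]
and this is the series \eqref{series}.
\end{proof}

It remains to exclude relations that hold only because $F$ is finite. The next
proposition is an elementary instance of the comparison between the cohomology of
an algebraic group and that of its group of rational points \cite{CPSK}.
Homogeneity refers to the weights of the variables.

\begin{proposition}\label{polynomial}
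Let $1\le k<Q-1$ and $k^2<Q$. Let $U$ be a group with underlying set $F^l$, identity
$0$, and coordinates $x_1,\dotsc,x_l$ of weights $1\le w_1\le\dotsb\le w_l<k$. Assume
that each $\partial x_i(g,h)$ is a homogeneous polynomial of weight $w_i$ in the
coordinates of $g$ and $h$ of weight less than $w_i$. Let $\psi\colon U\to F$ be a
function such that $\partial\psi$ is a homogeneous polynomial of weight $k$ and
\[
\psi(c^{w_1}x_1,\dotsc,c^{w_l}x_l)=c^k\psi(x_1,\dotsc,x_l).
\]
Then $\psi$ is a homogeneous polynomial of weight $k$.
\end{proposition}

\begin{proof}
The set $U_j$ where $x_1=\dotsb=x_{j-1}=0$ is a subgroup, and $x_j$ is additive on
it. We prove the claim on $U_j$ by descending induction on $j$. It holds on
$U_{l+1}=\{0\}$, because $c^k\ne1$.

Let $\eta(a)$ be the point with $x_j=a$ and all other coordinates zero, and put
$\phi(a)=\psi(\eta(a))$. Each $g\in U_j$ can be written $g=\eta(x_j(g))\,g'$ with
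$g'\in U_{j+1}$. Solving successively for the coordinates, we see that $x_i(g')$ is a
homogeneous polynomial of weight $w_i$ in the coordinates of $g$. By the induction
hypothesis,
\begin{equation}\label{phi}
\psi(g)=\phi(x_j(g))+(\text{a homogeneous polynomial of weight }k).
\end{equation}
Take $g=\eta(a)\eta(a')$. It follows that $\phi(a+a')-\phi(a)-\phi(a')$ is a
homogeneous polynomial of weight $k$ in $a,a'$, where both have weight $w_j$.

Write $\phi$ as a polynomial of degree less than $Q$. The last statement is then an
identity of polynomials. Suppose that $a^m$ occurs in $\phi$ and $mw_j\ne k$. Then
$(a+a')^m=a^m+a'^m$, so $m$ is a power of $p$. Also $\phi(c^{w_j}a)=c^k\phi(a)$, so
$mw_j\equiv k\bmod(Q-1)$.

If $m^2\le Q$, then $mw_j$ and $k$ both lie between $1$ and $Q-1$. So they are equal,
contrary to our assumption. If $m^2>Q$, put $m'=Q/m$. Then
$w_j\equiv km'\bmod(Q-1)$, and both sides lie between $1$ and $Q-1$. So $w_j=km'$,
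which contradicts $w_j<k$. Therefore $\phi$ is homogeneous of weight $k$, and
\eqref{phi} completes the induction.
\end{proof}

\begin{theorem}\label{degree}
Let $Q=q^{\deg P}>2$ and $w^2<Q$, and let $e_k$ be defined by \eqref{series}. Then
$\Gal(H_k/H_{k-1})\cong F^{e_k}$ for $1\le k\le w$, and
\[
[H_w:K]=(Q-1)\,Q^{e_1+\dotsb+e_w}.
\]
\end{theorem}

\begin{proof}
The hypotheses imply $w<Q-1$. We prove the following statement by induction on
$k\le w$: there are functions $x_i\in V_{w_i}$, with exactly $e_j$ of weight $j$ for
each $1\le j\le k$, which give a bijection from $G_k$ to $F^{e_1+\dotsb+e_k}$, and
such that $V_j$ consists of the homogeneous polynomials of weight $j$ in the $x_i$ for
every $j\le k$. For $k=0$ there is nothing to prove.

Assume the statement for $k-1$. The monomials of weight $k$ in the $x_i$ lie in
$V_k$. They are linearly independent functions, because their exponents are less than
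$Q$. Complete them to a basis of $V_k$ by $y_1,\dotsc,y_e$. By
Proposition~\ref{grading} c) and \eqref{series}, $e=e_k$.

Let $G'=\Gal(H/H_{k-1})$. By \eqref{kernel} and Proposition~\ref{grading} b),
\begin{equation}\label{additive}
\psi(gh)=\psi(g)+\psi(h)\qquad(\psi\in V_k,\ g\in G,\ h\in G').
\end{equation}
So $y=(y_1,\dotsc,y_e)\colon G'\to F^e$ is a homomorphism with kernel $\Gal(H/H_k)$.
Since $\delta G'=G'$, its image is stable under multiplication by $c^k$. If $c^k$ lay
in a proper subfield of $F$, of order $m$, then $Q-1$ would divide $k(m-1)$. This is
impossible, because $m^2\le Q$ and $k^2<Q$. Thus $\F_p[c^k]=F$, and $y(G')$ is an
$F$-subspace of $F^e$.

Suppose that $y(G')\ne F^e$. Then some nontrivial linear combination $\psi$ of the
$y_i$ vanishes on $G'$. By \eqref{additive}, $\psi$ is a function on $G_{k-1}$. By
Proposition~\ref{grading} and the induction hypothesis, we may apply
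Proposition~\ref{polynomial} with $U=G_{k-1}$. It shows that $\psi$ is a homogeneous
polynomial of weight $k$ in the $x_i$, contrary to the choice of the $y_i$.

Hence $y$ identifies $\Gal(H_k/H_{k-1})$ with $F^{e_k}$. By \eqref{additive}, the
$x_i$ and the $y_i$ together give the required bijection for $G_k$.
\end{proof}

\begin{example}
Let $q=2$. The series \eqref{series} is $1+x^3+x^4+2x^5+3x^6+5x^7+\dotsb$, so
$(e_1,\dotsc,e_7)=(0,0,1,1,2,2,4)$. If $P$ is any prime of degree $6$, then $H_2=C$,
and the multiple Gauss sums of weight at most $7$ give an extension of $C$ of degree
$64^{10}=2^{60}$.
\end{example}

\section{An explicit reciprocity law}

In this section we describe the primes which split in $H_w$. There is no restriction
on $w\ge1$. For a monic prime $v\ne P$ of $A$ and a nonempty tuple $\bs$, put
\[
\Phi_v(\bs)=\sum_{\deg v>d_1>\dotsb>d_r\ge0}\ \prod_{i=1}^r\prod_{j=1}^{d_i}
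(\xi-t^{q^j})^{-s_i}\ \in(A/v)\otimes_{\F_q}F .
\]
If all $s_i\le q$ and we write $t$ in place of $\xi$, this expression becomes the
finite multizeta value $\sum a_1^{-s_1}\dotsm a_r^{-s_r}\bmod v$, where the sum is over
monic polynomials with $\deg v>\deg a_1>\dotsb>\deg a_r$.

\begin{theorem}\label{reciprocity}
A prime $v\ne P$ splits completely in $H_w$ if and only if $\Phi_v(\bs)=0$ for every
nonempty $\bs$ of weight at most $w$.
\end{theorem}

\begin{proof}
Let $m=\deg v$, and let $\mathfrak v$ be a prime of $\cO_w$ above $v$. By
Proposition~\ref{upper}, $v$ is unramified, and it splits completely if and only if
$x^{q^m}\equiv x\bmod\mathfrak v$ for all $x\in\cO_w$. It is enough to test this on
generators. So the condition is that $\sigma^m\Psi\equiv\Psi$ modulo
$\mathfrak v\otimes F$, for the matrix $\Psi$ of each $\gamma(\bs)$ of weight at most
$w$. Iterating \eqref{matrix}, we get
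\[
\Psi=(1+N)(1+\sigma N)\dotsm(1+\sigma^{m-1}N)\,\sigma^m\Psi .
\]
For $j>i$, the $(j,i)$ entry of the product in front of $\sigma^m\Psi$ is
\[
L_{<m}(s_{i+1},\dotsc,s_j)\big|_{T=\xi}\equiv
u^{s_{i+1}+\dotsb+s_j}\,\Phi_v(s_{i+1},\dotsc,s_j).
\]
Since $u$ and $\Psi$ are invertible, the theorem follows.
\end{proof}

\begin{corollary}
If $Q>2$ and $w^2<Q$, then the primes $v$ such that $\Phi_v(\bs)=0$ for all nonempty
$\bs$ of weight at most $w$ have Dirichlet density $(Q-1)^{-1}Q^{-(e_1+\dotsb+e_w)}$.
\end{corollary}

\begin{proof}
Combine Theorems~\ref{degree} and \ref{reciprocity} with the Chebotarev density
theorem.
\end{proof}

\begin{example}
Let $q=2$, $\deg P\ge2$ and $w=1$. Proposition~\ref{relations} b) gives
\[
(\xi^2-\xi)\,\Phi_v(1)=(\xi^2-t^2)\bigl(1-v(\xi)^{-1}\bigr).
\]
So we recover the cyclotomic reciprocity law: $v$ splits completely in $H_1=C$ if and
only if $v\equiv1\bmod P$.
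\end{example}

\begin{remark}
We have treated only $A=\F_q[t]$. The identity of Proposition~\ref{relations} b) is
special to this ring, and we do not know the analogue of Theorem~\ref{main} in higher
genus. We also do not determine $[H_w:K]$ when $w^2\ge Q$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Abr} V.~A. Abrashkin, \emph{A ramification filtration of the Galois group of
a local field}, Amer. Math. Soc. Transl. Ser. 2 \textbf{166} (1995), 35--100.

\bibitem{AB} S.~Albayrak and J.~P. Bell, \emph{A refinement of Christol's theorem for
algebraic power series}, Math. Z. \textbf{300} (2022), 2265--2288.

\bibitem{AI} G.~W. Anderson and Y.~Ihara, \emph{Pro-$l$ branched coverings of
$\mathbf P^1$ and higher circular $l$-units}, Ann. of Math. (2) \textbf{128} (1988),
271--293.

\bibitem{AT90} G.~W. Anderson and D.~S. Thakur, \emph{Tensor powers of the Carlitz
module and zeta values}, Ann. of Math. (2) \textbf{132} (1990), 159--191.

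\bibitem{AT09} G.~W. Anderson and D.~S. Thakur, \emph{Multizeta values for $\F_q[t]$,
their period interpretation, and relations between them}, Int. Math. Res. Not. (2009),
no.~11, 2038--2055.

\bibitem{AP} B.~Angl\`es and F.~Pellarin, \emph{Universal Gauss--Thakur sums and
$L$-series}, Invent. Math. \textbf{200} (2015), 653--669.

\bibitem{Brown} F.~Brown, \emph{Mixed Tate motives over $\Z$}, Ann. of Math. (2)
\textbf{175} (2012), 949--976.

\bibitem{CCM} C.-Y. Chang, Y.-T. Chen and Y.~Mishiba, \emph{On Thakur's basis
conjecture for multiple zeta values in positive characteristic}, Forum Math. Pi
\textbf{11} (2023), e26.

\bibitem{Chen} H.-J. Chen, \emph{On shuffle of double zeta values over $\F_q[t]$},
J. Number Theory \textbf{148} (2015), 153--163.

\bibitem{CPSK} E.~Cline, B.~Parshall, L.~Scott and W.~van der Kallen, \emph{Rational
and generic cohomology}, Invent. Math. \textbf{39} (1977), 143--163.

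\bibitem{Goss} D.~Goss, \emph{Basic structures of function field arithmetic},
Springer, Berlin, 1996.

\bibitem{Hayes} D.~R. Hayes, \emph{Explicit class field theory for rational function
fields}, Trans. Amer. Math. Soc. \textbf{189} (1974), 77--91.

\bibitem{Hu} J.~Hu, \emph{Todd's relation conjecture and binary relations for multiple
zeta values in positive characteristic}, arXiv:2609.08263.

\bibitem{HHLL} J.~Hu, H.~Huang, L.~Lai and K.~Li, \emph{$\F_q$-linear relations among
Thakur's multiple zeta values in positive characteristic}, arXiv:2608.26636.

\bibitem{Ihara} Y.~Ihara, \emph{Some arithmetic aspects of Galois actions in the
pro-$p$ fundamental group of $\mathbb P^1-\{0,1,\infty\}$}, Proc. Sympos. Pure Math.
\textbf{70} (2002), 247--273.

\bibitem{IKLNP} B.-H. Im, H.~Kim, K.~N. Le, T.~Ngo Dac and L.~H. Pham,
\emph{Zagier--Hoffman's conjectures in positive characteristic}, Forum Math. Pi
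\textbf{12} (2024), e18.

\bibitem{IKN} B.-H. Im, H.~Kim and T.~Ngo Dac, \emph{The threshold for linear
independence of multiple zeta values in positive characteristic}, arXiv:2604.25451.

\bibitem{Lara} J.~A. Lara Rodr\'iguez, \emph{Relations between multizeta values in
characteristic $p$}, J. Number Theory \textbf{131} (2011), 2081--2099.

\bibitem{ND} T.~Ngo Dac, \emph{On Zagier--Hoffman's conjectures in positive
characteristic}, Ann. of Math. (2) \textbf{194} (2021), 361--392.

\bibitem{Pink} R.~Pink, \emph{Kummer theory for Drinfeld modules}, Algebra Number
Theory \textbf{10} (2016), 215--234.

\bibitem{Serre} J.-P. Serre, \emph{Galois cohomology}, Springer, Berlin, 1997.

\bibitem{Sharifi} R.~T. Sharifi, \emph{Relationships between conjectures on the
structure of pro-$p$ Galois groups unramified outside $p$}, Proc. Sympos. Pure Math.
\textbf{70} (2002), 275--284.

\bibitem{T04} D.~S. Thakur, \emph{Function field arithmetic}, World Scientific, River
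Edge, NJ, 2004.

\bibitem{T09} D.~S. Thakur, \emph{Relations between multizeta values for $\F_q[t]$},
Int. Math. Res. Not. (2009), no.~12, 2318--2346.

\bibitem{T10} D.~S. Thakur, \emph{Shuffle relations for function field multizeta
values}, Int. Math. Res. Not. (2010), no.~11, 1973--1980.

\bibitem{T17} D.~S. Thakur, \emph{Multizeta values for function fields: a survey},
J. Th\'eor. Nombres Bordeaux \textbf{29} (2017), 997--1023.

\end{thebibliography}

\end{document}
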